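\documentclass[11pt, letterpaper]{amsart}

\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bOh}{\mathbf{0}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing}
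\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}
\newcommand{\singng}{\sing_{\textnormal{non-gen}}}

\title[Generic mean curvature flow in $\RR^4$ and $\RR^5$]{Mean curvature flow with generic initial data in $\RR^4$ and $\RR^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Huisken's conjecture on generic singularities in $\RR^4$ and $\RR^5$: the mean curvature flow of a generic closed embedded hypersurface has only multiplicity-one spherical and cylindrical singularities. No bound on the entropy is assumed.

The main step is a generic multiplicity-one theorem, valid up to $\RR^7$. It rests on a maximum principle that controls the regularity scale by an arbitrarily small power of a positive Jacobi field.
\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces $M(t)\subset\RR^{n+1}$ form a mean curvature flow when their normal velocity is the mean curvature vector,
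\[
(\partial_t x)^\perp=\bH_{M(t)}(x).
\]
The singularities of the flow are modeled on self-shrinkers, which a priori may be singular and may carry multiplicity. Huisken conjectured that only round spheres and cylinders survive a generic perturbation of the initial hypersurface \cite[\#8]{Ilm03}. This is now a theorem in $\RR^3$. In higher dimensions it has been known under additional hypotheses, such as mean convexity or an upper bound on the Colding--Minicozzi entropy
\[
\lambda(M)=\sup_{x_0\in\RR^{n+1},\,t_0>0}\int_M(4\pi t_0)^{-\frac n2}e^{-\frac{|x-x_0|^2}{4t_0}} .
\]
We prove the conjecture in the next two dimensions with no such hypothesis. Precise versions of the following statements are Theorem \ref{theo:main} and Corollary \ref{coro:45}.

\begin{theorem}[Generic flow in $\RR^4$ and $\RR^5$, informal]
Every closed embedded hypersurface in $\RR^4$ or $\RR^5$ has arbitrarily small $C^\infty$ perturbations whose mean curvature flow has only multiplicity-one spherical and cylindrical singularities, for all time.
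\end{theorem}

\begin{theorem}[Generic multiplicity one up to $\RR^7$, informal]
Let $n\le 6$. Almost every leaf of a foliation by closed hypersurfaces in $\RR^{n+1}$ has a weak mean curvature flow with a smooth, multiplicity-one tangent flow at every point.
\end{theorem}

\subsection{Previous work on generic mean curvature flow}
Colding--Minicozzi \cite{CM12} identified the spheres and cylinders as the only entropy-stable smooth shrinkers. Chodosh--Choi--Mantoulidis--Schulze \cite{CCMSa} and Chodosh--Choi--Schulze \cite{CCS} used one-sided perturbations to reduce Huisken's conjecture in $\RR^3$ to Ilmanen's multiplicity-one conjecture. The latter was then proved in $\RR^3$ by Bamler--Kleiner \cite{BK}.

In higher dimensions, Chodosh--Choi--Mantoulidis--Schulze \cite{CCMSb} introduced a density drop argument which gives the conjecture in $\RR^4$ when $\lambda(M)\le\lambda(\SS^1)$. Chodosh--Mantoulidis--Schulze \cite{CMS} extended this to $\lambda(M)\le2$ in $\RR^4$ and $\RR^5$, and to $\lambda(M)\le\lambda(\SS^1)$ in $\RR^6$. The threshold $2$ is where multiplicity becomes possible. Above it, their results in $\RR^4$ and $\RR^5$ are conditional on a strong multiplicity-one conjecture \cite[Appendix A]{CMS}. For $n\geq3$, Han--Wang \cite{HW} recently proved multiplicity one at the first singular time, assuming a uniform bound on $\int|A|^n$.

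We do not prove the multiplicity-one conjecture for all flows. We show that enough of it holds for almost every flow in a one-sided family.

\subsection{Main results}
A \emph{shrinker} is a smooth, properly embedded $\Sigma^n\subset\RR^{n+1}$ of finite entropy with $\bH+\frac12x^\perp=0$. It is \emph{non-generic} if it is neither a hyperplane nor a rotation of some $\SS^j(\sqrt{2j})\times\RR^{n-j}$, $1\le j\le n$. Let $d(\Sigma)$ be the dimension of its \emph{spine}, the space of translations that preserve it, and put
\begin{equation}\label{eq:beta}
\beta(\Sigma)=2\sup_{0\neq\varphi\in C_c^\infty(\Sigma)}
\frac{\int_\Sigma\big((|A|^2+\frac12)\varphi^2-|\nabla\varphi|^2\big)e^{-|x|^2/4}}{\int_\Sigma\varphi^2e^{-|x|^2/4}} .
\end{equation}
Thus $\beta=-2\mu$, where $\mu$ is the lowest eigenvalue of the stability operator of \cite{CM12}. With $\sup\emptyset=-\infty$, set
\[
\fd(n,\Lambda)=\sup\{d(\Sigma)-\beta(\Sigma):\Sigma^n\text{ is a non-generic shrinker},\ \lambda(\Sigma)\le\Lambda\}.
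\]
For $n\le6$ and every $\Lambda<\infty$ we have (see Lemma \ref{lemm:shrinkers})
\begin{equation}\label{eq:d}
\fd(n,\Lambda)<n-4 .
\end{equation}

For a unit-regular integral Brakke flow $\cM$, let $\singng\cM$ be the set of points of $\supp\cM\cap\{t>0\}$ at which no tangent flow is a multiplicity-one hyperplane, round sphere or round cylinder. Tangent flows are only considered at negative times. By a \emph{foliation} $\{M_s\}$ we mean a smooth foliation of an open set by the boundaries of an increasing family of bounded smooth open sets.

\begin{theorem}\label{theo:main}
Let $2\le n\le6$ and $\Lambda<\infty$. Let $\{M_s\}_{s\in(-1,1)}$ be a foliation in $\RR^{n+1}$ with $\lambda(M_s)\le\Lambda$. For almost every $s$ there is a unit-regular integral Brakke flow $\cM$ starting from $M_s$ with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For every $X\in\supp\cM\cap\{t>0\}$ and $\gamma\in(0,1)$ there is a set $\cG\subset\NN$ of lower density at least $1-\gamma$ such that every tangent flow at $X$ along scales $e^{-k/2}$, $k\in\cG$, is a smooth shrinker of multiplicity one.
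\item If $\fd(n,\Lambda)<0$, then $\singng\cM=\emptyset$. Otherwise $\singng\cM$ has parabolic Hausdorff dimension at most $\fd(n,\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{coro:45}
Let $2\le n\le4$. The closed embedded hypersurfaces in $\RR^{n+1}$ whose flow has only multiplicity-one spherical and cylindrical singularities form an open and dense set in the $C^\infty$ topology. For each of them the unit-regular integral Brakke flow is unique and the level set flow does not fatten.
\end{corollary}
\begin{proof}
Density follows from \eqref{eq:d} and Theorem \ref{theo:main}, applied to the parallel hypersurfaces of a given one. The rest is a known consequence of the mean convex neighborhood theorem of Bamler--Lai \cite{BL}, together with \cite{HeW}. Namely, if one flow from $M$ has only such singularities, then it is the only flow, there is no fattening, and all nearby flows have only such singularities; see \cite[\S1.3]{BL} and \cite[\S\S1--2]{DHS}.
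\end{proof}

\begin{corollary}\label{coro:67}
Let $n\in\{5,6\}$. For almost every leaf of a foliation, the flow in Theorem \ref{theo:main} has $\dim\singng\cM<n-4$. Moreover, Corollary \ref{coro:45} holds for $n=5$ if every non-generic shrinker in $\RR^3$ has $\beta>3$. It holds for $n=6$ if the non-generic shrinkers in $\RR^3$ have $\beta>4$ and those in $\RR^4$ have $\beta>3$.
\end{corollary}
\begin{proof}
The first statement is \eqref{eq:d}. Under the stated hypotheses every non-generic $\Sigma^n$ has $\beta>d$, so $\fd(n,\Lambda)<0$ by Lemma \ref{lemm:shrinkers}.
\end{proof}

We have not been able to verify these eigenvalue bounds, which are the hypothesis $(\heartsuit)$ of \cite{CMS} without its entropy restriction. So the full conjecture remains open for $n\ge5$. For $n\ge7$ our proof of part (a) also fails, because non-flat stable minimal cones exist.

\subsection{Finitely many singularities}
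Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite[Theorem 1]{DHS} showed that if a flow has only multiplicity-one spherical and cylindrical singularities, then a $C^2$-small perturbation of its initial data makes the singularities non-degenerate and finite in number. Corollary \ref{coro:45} supplies their hypothesis.

\begin{corollary}
Every closed embedded hypersurface in $\RR^4$ or $\RR^5$ has arbitrarily small $C^2$ perturbations whose flow has finitely many singular points, each of them spherical or non-degenerate cylindrical.
\end{corollary}

\subsection{The method and its sources}
Differentiating the flows of a foliation in $s$ gives a positive Jacobi field $u$. Since the leaves sweep out finite volume, $u$ is integrable for almost every leaf, so it grows at most polynomially near \emph{every} point. We show that maintaining two nearby sheets forces $u$ to grow faster than any power.

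The fact that the logarithm of the distance between two sheets is a supersolution, and its use against multiplicity, are due to Bamler--Kleiner \cite{BK}. They control the necks between sheets by an integral curvature estimate special to surfaces, and we use $u$ instead. Controlling collapse by a positive Jacobi field is in the spirit of \cite{And,ALM}, and excluding multiplicity by stability goes back to White \cite{Whi00}. The comparison of $\beta$ with $d$ is the mechanism of \cite{CMS}; cf.\ \cite{FRS}. Lemma \ref{lemm:spine} is essentially \cite[Proposition 2.2]{CCMSb}. We reach weak flows through the graphical approximation of Evans--Spruck \cite{ES1,ES4}. The new ingredients are Propositions \ref{prop:max} and \ref{prop:mult-one}.

\subsection{Organization}
Section \ref{sec:static} concerns limits of smooth graphical flows. Section \ref{sec:max} proves the maximum principle, and Section \ref{sec:mult} deduces multiplicity one at most scales. Theorem \ref{theo:main} is proved in Section \ref{sec:proof}. Appendices \ref{app:approx} and \ref{app:shrinkers} collect standard facts about the approximation and about shrinkers.

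\section{Graphical flows and their static limits}\label{sec:static}

Throughout, $2\le n\le6$ and $m=n+1$. Points of $\RR^{m+1}=\RR^{n+1}\times\RR$ are written $\bx=(x,z)$.

A \emph{graphical flow} is a smooth mean curvature flow $\Gamma(t)\subset\RR^{m+1}$ of entire graphs over $\RR^{n+1}$, defined on a compact time interval, such that the graph function has bounded derivatives of each positive order and the entropy is at most a fixed constant $\Lambda_0$. Let $\nu$ be the upward unit normal. Let $u$ be a positive constant multiple of $\nu\cdot e_z$, and put $f=\log u$. With $\Box=\partial_t-\Delta_{\Gamma(t)}$ and $\Phi(\bx,t)=(4\pi t)^{-m/2}e^{-|\bx|^2/4t}$, we have
\begin{equation}\label{eq:box}
\begin{gathered}
\Box u=|A|^2u,\qquad \Box f=|A|^2+|\nabla f|^2,\qquad \Box(|\bx|^2+2mt)=0,\\
\Box\,\Phi(\bx-\by,t-s)=\frac{|(\bx-\by)^\perp|^2}{4(t-s)^2}\,\Phi(\bx-\by,t-s)\ge0 .
\end{gathered}
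\end{equation}
A \emph{supersolution} is a smooth function $w$ with $\Box w\ge0$. Ours will have polynomial growth, so the minimum principle applies. For a point $Y$ of the flow and an earlier time $t$, let $G_{Y,t}$ be the probability measure on $\Gamma(t)$ that represents the value at $Y$ of solutions to $\Box v=0$. Supersolutions satisfy $w(Y)\ge\int w\,dG_{Y,t}$.

\begin{definition}
The \emph{regularity scale} $r(\bx,t)$ at $\bx\in\Gamma(t)$ is the least $\rho>0$ for which some $\by\in\Gamma(t)\cap\bar B_\rho(\bx)$ satisfies
\[
|A(\by)|\ge1/\rho\qquad\text{or}\qquad \bOh\ne\by-\bx\perp T_\by\Gamma(t).
\]
\end{definition}

The function $r$ is lower semicontinuous, and it has a positive lower bound on any one graphical flow. If $r(\bx,t)\ge\rho$, then $\Gamma(t)\cap B_{\rho/4}(\bx)$ lies in a single graph over $T_\bx\Gamma(t)$ with slope at most $1$ and $|A|\le1/\rho$. Indeed, the intrinsic ball of radius $\rho/2$ is such a graph, and any other component would contain a local minimum of $|\cdot-\bx|$.

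\begin{lemma}\label{lemm:pseudo}
There is $C_0=C_0(m,\Lambda_0)$ such that if $t'<t$, $\bx'\in\Gamma(t')$, $\bx\in\Gamma(t)$ and
$r(\bx',t')\ge C_0(\sqrt{t-t'}+|\bx-\bx'|)$, then $r(\bx,t)>\sqrt{t-t'}$.
\end{lemma}
\begin{proof}
Take counterexamples with $C_0\to\infty$, normalized so that $(\bx,t)=(\bOh,0)$ and $t'=-1$. The slices at time $-1$ subconverge to a multiplicity-one hyperplane or to the empty set. The limit flow is supported in that set, contains $(\bOh,0)$, and has Gaussian density ratios at most $1$. By White's local regularity theorem \cite{Whi05} the flows converge smoothly to the hyperplane for $t\in(-1,0]$. Hence $r(\bOh,0)\to\infty$, a contradiction.
\end{proof}

\subsection{Static limits}
We treat two situations together. In the \emph{minimal case}, $\Gamma_i(t)$ are graphical flows and $\cL=\Delta$. In the \emph{shrinking case}, $\Gamma_i$ are Huisken rescalings $\tau\mapsto e^{\tau/2}\Gamma(-e^{-\tau})$ of graphical flows, and $\cL=\Delta-\frac12\bx\cdot\nabla$. In that case $r$ is computed on the rescaled slices and $\Box$ means $\partial_\tau-\cL$ along normal trajectories. Supersolutions remain supersolutions, and still $\Box u=|A|^2u$.

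Suppose that the $\Gamma_i$ are defined on $[-T_i,0]$ with $T_i\to\infty$. An integral varifold $V$ is their \emph{static limit} if it is stationary (for area in the minimal case, for Gaussian area in the shrinking case) and $\Gamma_i(t_i)\to V$ as measures whenever $t_i\to t<0$. Let $\reg V$ be the set where $V$ is smooth \emph{with multiplicity one}, and let $\sing V=\supp V\setminus\reg V$. By \cite{Whi05}, the convergence is smooth and single-sheeted near compact subsets of $\reg V\times(-\infty,0]$. We use this to regard functions on $\Gamma_i$ as functions on such subsets.

Let $\Sigma$ be a component of $\reg V$. For a connected smooth domain $D\Subset\Sigma$, let $\sigma(D)$ be the largest Dirichlet eigenvalue of $\cL+|A|^2$, and put $\sigma(\Sigma)=\sup_D\sigma(D)$. In the shrinking case $\beta=1+2\sigma$, and these numbers are unchanged by taking a product with $\RR$.

\begin{lemma}\label{lemm:growth}
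For $K\subset D$ compact there is $c>0$ such that, for any $t\le0$ and $l\ge2$, all large $i$ satisfy
\[
\inf_Ku_i(\cdot,t)\ge c\,e^{\sigma(D)l}\sup_Ku_i(\cdot,t-l).
\]
\end{lemma}
\begin{proof}
The parabolic Harnack inequality gives $u_i(\cdot,t-l+1)\ge c\sup_Ku_i(\cdot,t-l)$ on $D$. From that time on, compare $u_i$ with the solution of the Dirichlet problem for $\Box v=|A|^2v$ whose initial value is the first eigenfunction $\varphi$ of $D$. At time $t$ these solutions converge uniformly to $e^{\sigma(D)(l-1)}\varphi$ as $i\to\infty$.
\end{proof}

We call $\Sigma$ \emph{stochastically complete} if the minimal heat semigroup of $\cL$ on $\Sigma$ preserves the constant $1$.

\begin{lemma}\label{lemm:complete}
Let $t_0<0$. Suppose that $w_i$ are supersolutions on $[t_0-1,t_0]$ and $\bx_i\in\Gamma_i(t_0)$ are points such that, for a fixed $C$,
\[
w_i\ge-\log r-C,\qquad w_i\ge C^{-1}|\bx|^2-C,\qquad w_i(\bx_i,t_0)\le C .
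\]
Then the $\bx_i$ subconverge to a point $\bx_\infty\in\reg V$, and the component $\Sigma$ of $\reg V$ containing it is stochastically complete.
\end{lemma}
\begin{proof}
If $(\by_i,t_i)\to(\by,t)$ with $t<0$ and $r(\by_i,t_i)\ge\rho$, then $V$ is a multiplicity-one $C^{1,1}$ graph in $B_{\rho/4}(\by)$, and hence smooth there. This gives the first assertion.

Now let $D\Subset\Sigma$ be a smooth open set containing the compact set
\[
\{\by\in\Sigma:|\by|\le R,\ \dist(\by,\sing V)\ge1/R\}.
\]
By the same observation, $w_i+C\ge\Theta(R)$ on $\partial D\times[t_0-1,t_0]$ for large $i$, where $\Theta(R)\to\infty$ as $R\to\infty$. Let $v_i$ solve $\Box v_i=0$ in $D$ with initial value $1$ and boundary value $0$. The maximum principle gives $1-v_i\le(w_i+C)/\Theta(R)$. Evaluate at $(\bx_i,t_0)$ and let $i\to\infty$, then $R\to\infty$. This gives $(e^{\cL}1)(\bx_\infty)=1$. The strong maximum principle and the semigroup property give $e^{t\cL}1\equiv1$.
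\end{proof}

\subsection{Stable components}
We use the following results of Wickramasekera \cite[\S\S3, 18, 19]{Wic}, which extend those of Schoen--Simon \cite{SS}. Fix a smooth metric on $\RR^{m+1}$ and recall that $m\le7$. Let $\mathscr S$ be the class of stationary integral $m$-varifolds whose support has stable smooth part and has no \emph{classical singularity}. The latter is a point near which the support consists of three or more $C^{1,1/4}$ hypersurfaces meeting along a common boundary.
\begin{enumerate}[label=(W\arabic*)]
\item The support of an element of $\mathscr S$ is smooth away from a discrete set.
\item A sequence in $\mathscr S$ with locally bounded mass subconverges in $\mathscr S$. Near smooth points of the support of the limit, the supports are unions of ordered graphs that converge smoothly.
\item If the supports of two stationary integral $m$-varifolds meet in a set of zero $\cH^{m-1}$ measure, then they are disjoint.
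\end{enumerate}

\begin{lemma}\label{lemm:regular}
Let $\Sigma$ be a stochastically complete component of $\reg V$. Suppose that $V$ is stationary, and $\Sigma$ is stable, for some smooth conformal metric on $\RR^{m+1}$. Then the multiplicity-one varifold $|\Sigma|$ belongs to $\mathscr S$, the smooth part of $\bar\Sigma$ is $\Sigma$, and $\bar\Sigma$ is disjoint from $\supp(V-|\Sigma|)$.
\end{lemma}
\begin{proof}
Exhaust $\Sigma$ by smooth open sets $D_j\Subset\Sigma$. Let $v_j$ solve $\partial_tv_j=\cL v_j$ in $D_j$ with initial value $1$ and boundary value $0$. Then $v_j\uparrow1$ locally smoothly. For $\eta\in C_c^\infty(\RR^{m+1})$, integrating against the symmetric measure of $\cL$ gives
\[
\int_0^1\!\!\int\eta^2|\nabla v_j|^2=\frac12\int_{D_j}\eta^2\big(1-v_j(\cdot,1)^2\big)-2\int_0^1\!\!\int\eta v_j\nabla\eta\cdot\nabla v_j .
\]
So the left side is bounded. Since $\Sigma$ has finite area in balls, the right side then tends to zero. The functions $\zeta_j=\int_0^1v_j\,dt$ therefore have compact support in $\Sigma$, and $\zeta_j\to1$ in $W^{1,2}(\Sigma\cap B_R)$ for each $R$.

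Multiplying test vector fields by $\zeta_j$ shows that $|\Sigma|$ is stationary. By the monotonicity formula its density is at least $1$ on $\bar\Sigma$, so $\cH^m(\bar\Sigma\setminus\Sigma)=0$. Let $N\subset\bar\Sigma$ be a $C^1$ hypersurface, possibly with boundary. Then $1-\zeta_j\to0$ in $W^{1,2}_{\rm loc}(N)$, while $1-\zeta_j=1$ near $N\setminus\Sigma$. So $N\setminus\Sigma$ has zero capacity, and
\begin{equation}\label{eq:polar}
\cH^{m-1}(N\setminus\Sigma)=0 .
\end{equation}
This excludes classical singularities of $\bar\Sigma$. Multiplying test functions by $\zeta_j$ extends the stability inequality to the whole smooth part of $\bar\Sigma$. Thus $|\Sigma|\in\mathscr S$.

By (W1) and \eqref{eq:polar}, $\cH^{m-1}(\bar\Sigma\setminus\Sigma)=0$. The varifold $V-|\Sigma|$ is stationary and integral, and its support misses $\Sigma$. By (W3) its support misses $\bar\Sigma$. Every smooth point of $\bar\Sigma$ therefore lies in $\reg V$, and so in $\Sigma$.
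\end{proof}

\begin{lemma}\label{lemm:flat}
In the minimal case, a stochastically complete component $\Sigma$ of $\reg V$ with $\sigma(\Sigma)\le0$ is a hyperplane.
\end{lemma}
\begin{proof}
Lemma \ref{lemm:regular} applies with the Euclidean metric. Consider a tangent cone to $\bar\Sigma$, at a point or at infinity. By (W1) and (W2) it is smooth away from the vertex, and the convergence to it is smooth there. Its link is connected, by Frankel's theorem.

Since $\Sigma$ is a limit of graphs, it has a unit normal with $\nu\cdot e_z\ge0$, and hence so does the cone. On the link, $(\Delta+|A|^2)(\nu\cdot e_z)=0$. If $\nu\cdot e_z>0$, integration gives $A=0$. Otherwise $\nu\cdot e_z\equiv0$, so the cone is invariant in the $z$-direction and is smooth at the vertex. In both cases it is a hyperplane, possibly with multiplicity. By (W2), $\bar\Sigma$ is smooth and $R\sup_{\Sigma\cap B_R}|A|\to0$ along a sequence $R\to\infty$.
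\end{proof}

\section{A maximum principle for the regularity scale}\label{sec:max}

Let $\Gamma$ be a graphical flow on $[-1,0]$. For $t<0$ put
\[
\tau=-\log(-t),\qquad \xi=\frac{|\bx|^2}{-t},\qquad S=\bH-\frac{\bx^\perp}{2t}.
\]
Fix $0<\varsigma\le\inf r^2$ and define the smooth function
\begin{equation}\label{eq:Q}
Q(\bx,t)=\int_{-1}^t\int_{\Gamma(s)}|S(\by,s)|^2\,\Phi(\bx-\by,t-s+\varsigma)\,d\cH^m(\by)\,ds .
\end{equation}
By \eqref{eq:box}, $Q$ is a nonnegative supersolution. For $a,b>0$, the product $\Phi(\bx-\by,a)\Phi(\bx,b)$ equals $\Phi(\by,a+b)$ times a translate of $\Phi(\bx,\frac{ab}{a+b})$. The entropy bound and Huisken's monotonicity formula \cite{Hui} therefore give, for $t<-\varsigma$,
\begin{equation}\label{eq:Q-mean}
\int_{\Gamma(t)}Q\,\Phi(\bx,-t-\varsigma)\le\Lambda_0\int_{-1}^0\!\int_{\Gamma(s)}|S|^2\Phi(\by,-s)\le\Lambda_0^2 .
\end{equation}
For $\theta,L>0$ define
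\begin{equation}\label{eq:W}
W=\theta\big(f+\xi+(2m+1)\tau\big)+LQ .
\end{equation}
Since $\Box(\xi+(2m+1)\tau)=(\xi+1)/(-t)$, both $W$ and $W-\theta f$ are strict supersolutions.

\begin{proposition}\label{prop:max}
For every $\theta>0$ there are $L,\kappa>0$, depending only on $\theta,m,\Lambda_0$, with the following property. If the restriction of $-\log r-W$ to $\{t\le t_Y\}$ attains its maximum at $Y=(\bx_Y,t_Y)$, where $t_Y<0$, then
\[
r(Y)\ge\kappa\min\Big\{\sqrt{1+t_Y},\ \frac{\sqrt{-t_Y}}{1+\sqrt{\xi(Y)}}\Big\}.
\]
\end{proposition}

Here is the geometric picture. A new maximum cannot occur between two nearly flat sheets, because the logarithm of their distance is a supersolution. So it would have to occur at a small neck. A neck that moves is recorded by $Q$. A neck that does not move is an unstable minimal hypersurface, on which $u$ grows exponentially. In either case $W$ was much smaller in the past, and the maximum is not new. It is essential that $\theta$ can be arbitrarily small.

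\begin{proof}
Suppose there are counterexamples with $L=i$ and $\kappa=1/i$. Translate $Y$ to $(\bOh,0)$ and dilate parabolically so that $r(Y)=1$. We obtain flows $\Gamma_i$ on $[-T_i,0]$ with $T_i\to\infty$. On them $\varsigma\le1$ and $|S-\bH|\to0$ uniformly on compact sets. Put $w=W-W(Y)$ and normalize $u(Y)=1$. Then
\begin{equation}\label{eq:touch}
-\log r\le w\quad\text{for }t\le0,\qquad w(Y)=0 .
\end{equation}
Below, constants are independent of $i$ and $T$, and $i$ is large depending on $T$.

\smallskip
\emph{Step 1: the limit is static.} Let $T\ge2$. Since $r(Y)=1$, Lemma \ref{lemm:pseudo} gives $r(\bx,-T)\le C_0(\sqrt T+|\bx|)$. A convex function of a solution is a subsolution. So by \eqref{eq:touch}, every supersolution $w'$ on $[-T,0]$ that equals $w$ at time $-T$ satisfies
\begin{equation}\label{eq:lower}
w'\ge-\tfrac12\log\big(2C_0^2(T+|\bx|^2+2m(t+T))\big).
\end{equation}
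In particular $w'(Y)\ge-C\log T$.

Let $Q_T$ be the part of the integral \eqref{eq:Q} that comes from rescaled times $s\ge-T$. By \eqref{eq:box}, $Q-Q_T$ is a supersolution on $[-T,0]$, so we may take $w'=w-LQ_T$. This gives $Q_T(Y)\le Ci^{-1}\log T$. Consequently $\iint|\bH|^2\to0$ on compact subsets of $\{t<0\}$. The identity
\[
\frac d{dt}\int_{\Gamma_i(t)}\varphi=\int_{\Gamma_i(t)}D\varphi\cdot\bH-\varphi|\bH|^2
\]
and Allard's compactness theorem \cite{All} show that a subsequence has a static limit $V$. Since $Y$ lies on each flow, $\bOh\in\supp V$ by monotonicity.

\smallskip
\emph{Step 2: the component through the origin.} By \eqref{eq:lower}, for a suitable $C$ the supersolution $\hat w=w+|\bx|^2+2m(t+2)+C$ satisfies $\hat w\ge\frac12|\bx|^2$ and $\hat w\ge-\log r$ on $[-2,0]$. For $\delta\in(0,1)$, apply the minimum principle on $[-\delta,0]$ to $\hat w+\delta^{-1}(|\bx|^2+2m(t+\delta))$. We find $\bx_i\in\Gamma_i(-\delta)$ with
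\[
\hat w(\bx_i,-\delta)+\delta^{-1}|\bx_i|^2\le C_1,
\]
where $C_1$ does not depend on $\delta$. Thus $r(\bx_i,-\delta)\ge e^{-C_1}$. Fix $\delta$ so small that $|\bx_i|\le e^{-C_1}/100$. Then $\bOh$ and $\lim\bx_i$ lie in the same component $\Sigma$ of $\reg V$. By Lemma \ref{lemm:complete}, $\Sigma$ is stochastically complete.

\smallskip
\emph{Step 3: $\Sigma$ is stable.} The function $w-\theta f$ is a supersolution that vanishes at $Y$. Applying \eqref{eq:lower} to the solution with initial value $w(\cdot,-T)$, we get
\[
\theta\int f\,dG_{Y,-T}\ge\int w\,dG_{Y,-T}\ge-C\log T .
\]
Also $\int e^f\,dG_{Y,-T}\le1$. So the negative part of $f$ has mean at most $C\log T$. By Chebyshev's inequality there is $N$, independent of $i$ and $T$, with
\begin{equation}\label{eq:E}
G_{Y,-T}(E_i)\ge\tfrac34,\qquad E_i=\{u(\cdot,-T)\ge T^{-N}\}.
\end{equation}

Let $p_t$ be the minimal heat kernel of $\Sigma$ with pole $\bOh$. By \eqref{eq:box} and the maximum principle, $p_t\le\Phi(\cdot,t)$. Hence $\|p_t\|_{L^2}^2=p_{2t}(\bOh)\le Ct^{-m/2}$, and the spectral theorem gives $\|\partial_tp_t\|_{L^2}\le Ct^{-1-m/4}$. Use this inside $B_{R\sqrt T}$ and the Gaussian bound outside, together with the area bound. For $\eta\in(0,\frac12)$ we obtain
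\[
\|p_T-p_{(1-\eta)T}\|_{L^1(\Sigma)}\le C\eta R^{m/2}+Ce^{-R^2/8}.
\]
Fix $R$ and then $\eta$, independently of $T$, so that the right side is at most $\frac14$.

Choose points $Y_i'$ of $\Gamma_i$ at time $-\eta T$ converging to $(\bOh,-\eta T)$. On any $D\Subset\Sigma$, the measures $G_{Y,-T}$ and $G_{Y_i',-T}$ dominate Dirichlet heat kernels, which converge to those of $D$ as $i\to\infty$. As $D$ exhausts $\Sigma$, the latter increase to $p_T$ and $p_{(1-\eta)T}$, and these have mass one by Step 2. So for large $i$ the two probability measures differ by at most $\frac12$ on every set. By \eqref{eq:E},
\[
u(Y_i')\ge\int u\,dG_{Y_i',-T}\ge\tfrac14T^{-N}.
\]
Lemma \ref{lemm:growth} now gives $1=u(Y)\ge c_De^{\sigma(D)\eta T}T^{-N}$ for each $D\ni\bOh$ and all large $T$. Hence $\sigma(\Sigma)\le0$.

\smallskip
\emph{Step 4: two sheets.} By Lemma \ref{lemm:flat}, $\Sigma$ is a hyperplane. So for large $i$ and $t\in[-1,0]$, the set $\Gamma_i(t)\cap B_5$ consists of a sheet that is $C^2$-close to $\Sigma$ and a remainder $\Gamma'(t)$ that stays away from $\Sigma$. Fix such an $i$. For $(\bx,t)$ near $Y$, a nearest point of $\Gamma'(t)$ at distance less than $2$ is a critical point of $|\cdot-\bx|$. Thus $r(\bx,t)$ is at most its distance from $\bx$. Moreover, the point $\by_0$ that realizes $r(Y)=1$ cannot lie on the nearly flat sheet. It follows that $\by_0\in\Gamma'(0)$, $|\by_0|=1$, and $\by_0\perp T_{\by_0}\Gamma'(0)$. By \eqref{eq:touch},
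\[
F(\bx,\by,t)=\log|\by-\bx|+w(\bx,t)\ge0
\]
for $(\bx,\by,t)$ near $(\bOh,\by_0,0)$ with $t\le0$, with equality at that point.

Choose orthonormal bases $e_k$ of $T_\bOh\Gamma_i(0)$ and $e_k'$ of $T_{\by_0}\Gamma_i(0)$ with $e_k=e_k'$ for $k\ge2$ and $e_1\cdot e_1'=\cos\vartheta\ge0$. Then $(e_1\cdot\by_0)^2=\sin^2\vartheta$. Sum the second derivatives of $F$ along the pairs of geodesics with velocities $(e_k,e_k')$:
\begin{align*}
0&\le\Delta w+\by_0\cdot(\bH(\by_0)-\bH(\bOh))+|e_1'-e_1|^2-2\sin^2\vartheta\\
&=\Delta w+\by_0\cdot(\bH(\by_0)-\bH(\bOh))-2\cos\vartheta\,(1-\cos\vartheta).
\end{align*}
On the other hand, $0\ge\partial_tF=\partial_tw+\by_0\cdot(\bH(\by_0)-\bH(\bOh))$. Therefore $\Box w(Y)\le0$. This is impossible, since $w$ is a strict supersolution.
\end{proof}

\section{Multiplicity one at most scales}\label{sec:mult}

Let $\{M_s\}$ be as in Theorem \ref{theo:main}. It suffices to treat $|s|\le s_*$ for a fixed $s_*<1$. The following lemma is proved in Appendix \ref{app:approx}. Its constants do not depend on $\eps$ or $s$.

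\begin{lemma}\label{lemm:approx}
There are functions $\psi^\eps(x,t)$, $\eps\in(0,1)$, converging locally uniformly on $\RR^{n+1}\times[0,\infty)$ to a function $\psi$ as $\eps\to0$, such that
\[
\Gamma^{\eps,s}(t)=\{(x,z):\eps z=\psi^\eps(x,t)-s\}
\]
is a graphical flow on every compact time interval, and the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The function $u=\eps^{-1}\nu\cdot e_z$ satisfies $u\ge c>0$. For Borel $\Xi\ge0$,
\begin{equation}\label{eq:coarea}
\int_\RR\int_0^\infty\!\!\int_{\Gamma^{\eps,s}(t)}\Xi\,u\,d\cH^m\,dt\,ds=\int_0^\infty\!\!\int_{\RR^{m+1}}\Xi\,d\bx\,dt .
\end{equation}
\item For some $t_*>0$ we have $r\ge c\sqrt t\,(1+|z|)^{-5}$ when $0<t\le t_*$.
\item Suppose that $\eps_j\to0$ and
\begin{equation}\label{eq:L1}
\sup_j\int_0^R\!\!\int_{\Gamma^{\eps_j,s}(t)\cap B_R}u<\infty\qquad\text{for every }R.
\end{equation}
Then a subsequence of $\Gamma^{\eps_j,s}$ converges, at almost every time, to $\cM\times\RR$. Here $\cM$ is a unit-regular integral Brakke flow starting from $M_s$, with support in a fixed compact set.
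\end{enumerate}
\end{lemma}

\begin{definition}
A flow $\cM$ as in (iii) is \emph{admissible} if $\{\psi=s\}$ has empty interior in space-time. We call $s$ its \emph{level}, and write $\Gamma^j$ for its approximating sequence.
\end{definition}

The interior condition excludes only countably many $s$. If $X=(x_0,t_0)\in\supp\cM$, then the Gaussian areas of $\cM$ centered at $X$ are at least $1$. The entropy bound then gives $R_1,c>0$ such that
\begin{equation}\label{eq:mass}
\liminf_{j\to\infty}\cH^m\big(\Gamma^j(t)\cap B_{R_1\sqrt{t_0-t}}(x_0,0)\big)\ge c\,(t_0-t)^{m/2}
\end{equation}
for almost every $t\in(0,t_0)$.

\begin{proposition}\label{prop:mult-one}
For $\gamma\in(0,1)$ there is $b=b(n,\gamma)$ with the following property. Let $\cM$ be admissible and $X\in\supp\cM\cap\{t>0\}$. Then there is $\cG\subset\NN$, of lower density at least $1-\gamma$, such that every tangent flow at $X$ along scales $e^{-k/2}$, $k\in\cG$, is a smooth multiplicity-one shrinker with $\beta\le b$.
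\end{proposition}

\begin{proof}
Put $\theta=\gamma/16m$ and $g=8m/\gamma$, and take $L,\kappa$ from Proposition \ref{prop:max}. Translate $X$ to the space-time origin, and dilate so that some small positive original time becomes $-1$. Tangent flows are self-similar, so the fixed dilation does not affect the statement. By Lemma \ref{lemm:approx}(ii),
\begin{equation}\label{eq:layer}
r\ge c(1+|\bx|)^{-5}\quad\text{on }\Gamma^j(t)\text{ for }-1\le t\le-1+c .
\end{equation}
Constants may now depend on $X$ and $\gamma$, but not on $j$ or $k$. Define $W$ on $\Gamma^j$ by \eqref{eq:W}, with $\varsigma=\varsigma_j\to0$, and set
\[
\phi_j(\tau)=\inf_{\Gamma^j(-e^{-\tau})}W,\qquad \omega_j(k)=\max\Big\{0,\ \sup_{\tau\le k}\,(-\log r-W)\Big\}.
\]
The infimum and supremum are attained, because $W\to\infty$ at spatial infinity.

\smallskip
\emph{Step 1: $W$ grows slowly.} The function $\phi_j$ is nondecreasing, and $\phi_j(0)\ge-C$. Consider the part of $\Gamma^j$ where $k\le\tau\le k+1$ and $\xi\le R_1^2$. By \eqref{eq:mass}, its space-time measure is at least $ce^{-(m+2)k/2}$ for large $j$. By \eqref{eq:L1} and \eqref{eq:Q-mean}, it contains a point where $u\le Ce^{(m+2)k/2}$ and $Q\le C$. Hence
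\begin{equation}\label{eq:slow}
\phi_j(k)\le4m\theta k+C\qquad\text{for }j\ge j(k).
\end{equation}

We also have
\begin{equation}\label{eq:delay}
W\ge\phi_j(\tau-1)+\tfrac12\theta\xi\qquad\text{for }\tau\ge1 .
\end{equation}
To see this, let $t_1$ be the time corresponding to $\tau-1$. The supersolution
\[
\theta\Big(f+\frac{|\bx|^2+2m(t-t_1)}{-t_1}+(2m+1)(\tau-1)\Big)+LQ
\]
equals $W$ at time $t_1$, and it is at most $W-(1-e^{-1})\theta\xi$ at time $t_1/e$.

\smallskip
\emph{Step 2: the good scales.} We have $W\ge\theta\xi-C$. So \eqref{eq:layer} and Proposition \ref{prop:max} give $\omega_j(1)\le C$. Now suppose that $k\ge1$ and $\omega_j(k+1)>\omega_j(k)$. Then $\omega_j(k+1)$ is attained at a point with $k<\tau\le k+1$. At that point Proposition \ref{prop:max} gives $-\log r\le\frac\tau2+\log(1+\sqrt\xi)-\log\kappa$. Using \eqref{eq:delay}, we conclude in all cases that
\begin{equation}\label{eq:recursion}
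\omega_j(k+1)\le\max\Big\{\omega_j(k),\ \frac{k+1}2-\phi_j(k-1)+C_2\Big\}.
\end{equation}
Pass to a subsequence so that $\phi_j(k)\to\phi(k)$ and $\omega_j(k)\to\omega(k)$ for all integers $k\geq 0$. Put $h_k=\omega(k)+\phi(k-2)-\frac k2-C_2$ for $k\geq 2$. By \eqref{eq:recursion},
\[
h_{k+1}\le\max\big\{0,\ h_k+\phi(k-1)-\phi(k-2)-\tfrac12\big\}.
\]
Summing the increments of $h_k^+$ gives
\[
\tfrac12\#\{3\le k\le N:h_k>0\}\le h_2^++\phi(N)-\phi(0).
\]
By \eqref{eq:slow}, the set $\{h_k>0\}$ has upper density at most $8m\theta=\gamma/2$.

Let $\cG$ be the set of $k\ge3$ such that
\begin{equation}\label{eq:good}
h_k\le0\qquad\text{and}\qquad\phi(k)-\phi(k-l)\le g\theta l\quad\text{for }l=1,\dots,k .
\end{equation}
Working downward from $N$, we can cover those $k\le N$ that violate the second condition by disjoint intervals $(k-l,k]$, on each of which $\phi$ increases by more than $g\theta l$. So they have upper density at most $4m/g=\gamma/2$. Thus $\cG$ has lower density at least $1-\gamma$.

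\smallskip
\emph{Step 3: the limit along good scales.} Let $k_i\to\infty$ be a sequence in $\cG$ that gives a tangent flow $\sqrt{-t}\,V_0$. Choose $j_i$ so large that:
\begin{itemize}
\item the Huisken rescalings of $\Gamma^{j_i}$, with $\tau$ shifted by $k_i$, have static limit $V=V_0\times\RR$;
\item $\phi_{j_i}$ and $\omega_{j_i}$ are within $1$ of $\phi$ and $\omega$ at $0,1,\dots,k_i$, and $\varsigma_{j_i}\le\frac12e^{-k_i}$.
\end{itemize}
Put $w_i=W-\phi(k_i)$. In the rescaled variables, \eqref{eq:delay} and \eqref{eq:good} give, for $-2\le\tau\le0$,
\[
-\log r\le w_i+\phi(k_i)+\omega(k_i)-\tfrac{k_i}2+2\le w_i+C,\qquad w_i\ge\tfrac12\theta|\bx|^2-C .
\]
At a minimum point $\bx_i$ of $w_i(\cdot,-1)$ we have $w_i\le1$. By Lemma \ref{lemm:complete}, the $\bx_i$ subconverge to a point of a stochastically complete component $\Sigma=\Sigma_0\times\RR$ of $\reg V$.

Multiply $u$ by a constant so that $w_i=\theta(f+|\bx|^2+(2m+1)\tau)+LQ$. Then $f(\bx_i,-1)\le C$. Let $K\subset\Sigma$ be a small closed ball about $\lim\bx_i$, and let $l\geq 3$ be an integer. At time $-l$ we have $w_i\ge-g\theta l-1$ by \eqref{eq:good}. By \eqref{eq:Q-mean}, some point of $K$ has $Q\le C_K$ at that time. Therefore $\sup_Kf(\cdot,-l)\ge-gl-C_K$ for large $i$, where $C_K$ does not depend on $l$. Letting $l\to\infty$ in Lemma \ref{lemm:growth} gives $\sigma(\Sigma)\le g$. That is, $\beta(\Sigma_0)\le b:=1+2g$.

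By Lemma \ref{lemm:weight}, $V$ is stationary and $\Sigma$ is stable for a suitable conformal metric, so Lemma \ref{lemm:regular} applies. The set $\bar\Sigma\setminus\Sigma$ is discrete and invariant in the $z$-direction, so it is empty. Thus $\Sigma_0$ is a smooth shrinker, disjoint from the support of $V_0-|\Sigma_0|$. The supports of any two nonzero varifolds that are stationary for Gaussian area intersect; this is the Frankel property \cite[Corollary C.4]{CCMSa}. Hence $V_0=|\Sigma_0|$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

Part (a) holds for every admissible flow, by Proposition \ref{prop:mult-one}. The idea for (b) is that the non-generic points of \emph{all} admissible flows occupy about $\rho^{-d}$ balls of radius $\rho$. Near each such point $u$ has size $\rho^{1-\beta}$, and by \eqref{eq:coarea} this can happen in a given ball only for a set of levels of measure about $\rho^\beta$.

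\begin{lemma}\label{lemm:spine}
Let $\Sigma,\Sigma'$ be shrinkers with $\Sigma$ non-generic, and let $\Omega$ be a component of $\RR^{n+1}\setminus\Sigma$. If
\[
x_0+\sqrt{t_0-t}\,\Sigma'\subset\sqrt{-t}\,\bar\Omega\qquad\text{for all }t<\min\{0,t_0\},
\]
then $t_0=0$ and $x_0$ lies in the spine of $\Sigma$.
\end{lemma}
\begin{proof}
We follow \cite{CCMSb}. For small $\rho>0$ we have $\rho x_0+\sqrt{1+\rho^2t_0}\,\Sigma'\subset\bar\Omega$. Letting $\rho\to0$, the Frankel property and the strong maximum principle give $\Sigma'=\Sigma$. Differentiating at $\rho=0$ gives $x_0\cdot\nu\ge0$, where $\nu$ points into $\Omega$. This function satisfies $(\Delta-\frac12x\cdot\nabla+|A|^2)(x_0\cdot\nu)=0$. If it were positive, we would have $\beta(\Sigma)\le1$, contrary to Lemma \ref{lemm:shrinkers}. So it vanishes, and $x_0$ lies in the spine. Differentiating in $\rho^2$ now gives $t_0\,x\cdot\nu\ge0$. The mean curvature of $\Sigma$ changes sign, so $t_0=0$.
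\end{proof}

Put $\fd_*=\max\{\fd(n,\Lambda),-1\}$. Fix $\alpha\ge0$ with $\alpha>\fd_*$, and then $\gamma\in(0,\frac12)$ with
\begin{equation}\label{eq:gamma}
(2n+9)\gamma\le\tfrac12(\alpha-\fd_*).
\end{equation}
Let $b$ be given by Proposition \ref{prop:mult-one}. Let $\cK$ be the set of non-generic shrinkers with $\lambda\le\Lambda$ and $\beta\le b$. It is compact by Lemma \ref{lemm:shrinkers}.

We say that $\cM$ is \emph{$\delta$-close to $\Sigma$ at $(X,\rho)$} if its Huisken rescaling about $X$ is, in $B_{1/\delta}$ and for $|\tau+2\log\rho|\le1/\delta$, a multiplicity-one graph over $\Sigma$ with $C^3$ norm at most $\delta$.

\subsection{Growth of $u$}
Let $\cM$ be admissible, and translate $X\in\supp\cM$ to the origin. Put $R_0^2=4m+2$, and let $\fm_j(\tau)$ be the infimum of $u$ over $\Gamma^j(t)\cap\bar B_{R_0\sqrt{-t}}$, where $t=-e^{-\tau}$. Comparing $u$ with the solution
\[
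\fm_j(\tau)\Big(1-\frac{|\bx|^2+2m(t'-t)}{R_0^2|t|}\Big)
\]
shows that
\begin{equation}\label{eq:persist}
u\ge\tfrac12\fm_j(\tau)\qquad\text{on }\Gamma^j(t')\cap\bar B_{\sqrt{-t}}\quad\text{for }t\le t'\le0 .
\end{equation}

Given $\Sigma\in\cK$, choose a domain $D\subset\Sigma\times\RR$ that contains $(\Sigma\times\RR)\cap\bar B_{R_0+1}$ and has $1+2\sigma(D)>\beta(\Sigma)-\gamma$. By Lemma \ref{lemm:growth} and a contradiction argument, there are $l_\Sigma\in\NN$ and $\delta_\Sigma>0$ such that, whenever $\cM$ is $\delta_\Sigma$-close to $\Sigma$ at $(X,e^{-\tau/2})$,
\[
\fm_j(\tau+l_\Sigma)\ge e^{(\beta(\Sigma)-\gamma-1)l_\Sigma/2}\,\fm_j(\tau)\qquad\text{for large }j.
\]

Cover $\cK$ by compact neighborhoods $\cK_1,\dots,\cK_J$ of shrinkers $\Sigma_1,\dots,\Sigma_J\in\cK$. Take them so small that every element of $\cK_a$ is $\frac12\delta_{\Sigma_a}$-close to $\Sigma_a$ and has $d\le d(\Sigma_a)$. Put
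\[
d_a=d(\Sigma_a),\quad \beta_a=\beta(\Sigma_a)-\gamma\quad(1\le a\le J),\qquad d_0=n+3,\quad\beta_0=0 .
\]
Let $l$ be a large common multiple of the $l_{\Sigma_a}$ with $q:=e^{-l/2}\le1/R_0$. We will choose $l$ below, and then $\delta>0$ small depending on $l$.

Say that $(\cM,X)$ has \emph{type} $a_i=a\ge1$ at step $i$ if $\cM$ is $\delta$-close to an element of $\cK_a$ at $(X,q^i)$, taking the least such $a$. If there is none, put $a_i=0$. Iterating the last inequality when $a_i\ge1$, and using \eqref{eq:persist} when $a_i=0$, we get
\begin{equation}\label{eq:step}
\fm_j(l(i+1))\ge q^{1-\beta_{a_i}}\fm_j(li)\qquad\text{for large }j,
\end{equation}
provided that $q^{2i}$ is less than the original time of $X$.

\subsection{Covering the non-generic points}
\begin{lemma}\label{lemm:cover}
There is $C_n$ such that the following holds if $\delta$ is small depending on $q$ and the $\cK_a$. In any parabolic ball of radius $q^i$, the points at which some admissible flow has type $a$ at step $i$ can be covered by $C_nq^{-d_a}$ parabolic balls of radius $q^{i+1}$.
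\end{lemma}
\begin{proof}
For $a=0$ this is a volume count. Suppose it fails for some $a\ge1$ along a sequence $\delta\to0$. After rescaling and passing to a limit, we obtain at least $C_nq^{-d_a}$ points of a closed unit parabolic ball, pairwise at distance at least $q$. Each is the center of a limit flow modeled on an element of $\cK_a$. Translate one of them to the origin and call its shrinker $\Sigma$. It suffices to show that any other one, say $(x_0,t_0)$ with shrinker $\Sigma'$, has $t_0=0$ and $x_0$ in the spine of $\Sigma$. This is impossible when $C_n$ is large.

Let $s,s'$ be the levels of the two admissible flows in question. Each $\Gamma^j$ separates the regions where $\psi^{\eps_j}-s-\eps_jz$ is positive and negative, and the convergence is smooth and single-sheeted. So, along a subsequence, we can label the two sides $\Omega^\pm$ of $\Sigma$ such that $\pm(\psi-s)\ge0$ on any given compact subset of $\{x\in\sqrt{-t}\,\Omega^\pm,\ t<0\}$, once $\delta$ is small. The same holds for the second flow and $s'$.

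By symmetry we may assume that $s'\ge s$ along the subsequence. Suppose that $x_0+\sqrt{t_0-t}\,\Sigma'$ meets $\sqrt{-t}\,\Omega^-$ for some $t<\min\{0,t_0\}$. Then the positive side of the second flow meets the negative side of the first in an open set, on which $s'\le\psi\le s$. This contradicts admissibility. So Lemma \ref{lemm:spine} applies with $\Omega=\Omega^+$.
\end{proof}

For a word $\ba=(a_0,\dots,a_{N-1})$ in $\{0,\dots,J\}$, let $E_\ba$ be the set of points $X$ such that some admissible $\cM$ has $X\in\singng\cM$ and has these types at $X$. By Lemma \ref{lemm:cover}, $E_\ba$ is covered by a family $\mathcal P_\ba$ of at most $C\prod_i(C_nq^{-d_{a_i}})$ parabolic balls of radius $q^N$. For $P\in\mathcal P_\ba$, let $\hat P$ be the product of the doubled ball with the interval $\{|z|<q^N\}$. Its volume is $Cq^{N(n+4)}$.

Call $\ba$ \emph{typical} if at most $2\gamma N$ of its letters are $0$. Define
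\[
\Xi_\alpha=\sum_{N}\ \sum_{\substack{\ba\text{ typical}\\\text{of length }N}}\ \sum_{P\in\mathcal P_\ba}q^{N\alpha}\,\Xi_P,
\qquad \Xi_P=q^{-N(n+4)}\Big(\prod_iq^{\beta_{a_i}}\Big)\mathbf 1_{\hat P}.
\]
For $a\ge1$ we have $d_a-\beta_a\le\fd_*+\gamma$. So a typical word satisfies
\[
\sum_i(d_{a_i}-\beta_{a_i})\le N(\fd_*+\gamma)+2\gamma N(n+4).
\]
By \eqref{eq:gamma},
\begin{equation}\label{eq:Xi}
\int\Xi_\alpha\,d\bx\,dt\le C\sum_N\big((J+1)C_nq^{(\alpha-\fd_*)/2}\big)^N .
\end{equation}
Since $J$ does not depend on $l$, we can fix $l$ so large that this is finite. We then fix $\delta$.

Now let $\cM$ be admissible and $X\in\singng\cM$. The tangent flows along the set $\cG$ of Proposition \ref{prop:mult-one} belong to $\cK$. They are self-similar, and the convergence to them is smooth. So $a_i\neq0$ whenever $i$ is large and $[li,l(i+1))$ meets $\cG$. It follows that the word $\ba$ of $X$ of length $N$ is typical for all large $N$. Let $P\in\mathcal P_\ba$ contain $X$. By \eqref{eq:step}, \eqref{eq:persist}, \eqref{eq:mass} and the bound $u\ge c$,
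\[
\liminf_{j\to\infty}\iint_{\Gamma^j\cap\hat P}u\ge c_X\,q^{N(n+3)}\prod_iq^{1-\beta_{a_i}},
\]
where $c_X>0$ does not depend on $N$. After decreasing $c_X$ if necessary, this reads
\begin{equation}\label{eq:cost}
\liminf_{j\to\infty}\iint_{\Gamma^j}\Xi_P\,u\ge c_X .
\end{equation}

\subsection{Conclusion}
If $\fd(n,\Lambda)<0$, take $\alpha=0$. Otherwise take a sequence $\alpha\downarrow\fd(n,\Lambda)$. By \eqref{eq:Xi} there is an integrable function $\Xi$ that dominates a positive continuous function and a positive multiple of each of these $\Xi_\alpha$. By \eqref{eq:coarea} and Fatou's lemma, for almost every $s$ there is a sequence $\eps_j\to0$ with
\[
\sup_j\iint_{\Gamma^{\eps_j,s}}\Xi\,u<\infty .
\]
In particular \eqref{eq:L1} holds. Discarding countably many $s$ and passing to a subsequence, we obtain an admissible flow $\cM$ starting from $M_s$.

Fix $c>0$, and consider the balls $P$ in the definition of $\Xi_\alpha$ for which the left side of \eqref{eq:cost} is at least $c$. By Fatou's lemma, the sum of the $\alpha$-th powers of their radii is finite. Every $X\in\singng\cM$ with $c_X\ge c$ lies in such a ball of radius $q^N$ for all large $N$. So these points form an empty set if $\alpha=0$, and a set of zero parabolic $\cH^\alpha$ measure if $\alpha>0$. Letting $c\to0$ proves (b). \qed

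\appendix

\section{The graphical approximation}\label{app:approx}

\begin{proof}[Proof of Lemma \ref{lemm:approx}]
Fix $s_*<s_1<s_2<1$. Let $\chi$ be smooth and nondecreasing, with $\chi(s)=s$ for $|s|\le s_1$ and $\chi'(s)=0$ for $|s|\ge s_2$. Define $\psi_0=\chi(s)$ on $M_s$, and extend it by constants to a smooth function on $\RR^{n+1}$. Let $\eps^{-1}\psi^\eps$ be the graphical mean curvature flow starting from $\eps^{-1}\psi_0$. By \cite{EH} it exists for all time, with bounded derivatives and $|D\psi^\eps|\le\sup|D\psi_0|$. By \cite[\S4]{ES1}, $\psi^\eps$ converges locally uniformly to the level set solution $\psi$ with initial value $\psi_0$.

Almost every level set of $\psi_0$ is empty or a leaf $M_s$ with $|s|\le s_2$. So the coarea formula gives, for every ball $B_\rho(x_0,z_0)$,
\[
\cH^m(\Gamma^{\eps,s}(0)\cap B_\rho)\le C\rho^{n+1}+\frac1\eps\int_{B_\rho(x_0)\cap\{|\psi_0-s-\eps z_0|<\eps\rho\}}|D\psi_0|\le C\rho^{n+1}.
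\]
This bounds the entropy at time $0$, and hence at all times.

(i) We have $u=(\eps^2+|D\psi^\eps|^2)^{-1/2}\ge c$. For fixed $t$, the hypersurfaces $\Gamma^{\eps,s}(t)$ are the level sets of $\psi^\eps-\eps z$, whose gradient has length $1/u$. So \eqref{eq:coarea} is the coarea formula.

(ii) The supremum of $|A|/(\nu\cdot e_z)$ is nonincreasing in time \cite[\S4]{EH}. Thus $|A|\le C\eps^{-2}$, and the graph function has Hessian at most $C\eps^{-5}$. This gives $r\ge c\eps^5$ everywhere, which proves (ii) where $|z|\ge c_1/\eps$ for any fixed $c_1>0$. If $c_1$ is small, then on $\Gamma^{\eps,s}(0)\cap\{|z|\le3c_1/\eps\}$ we have $|D\psi_0|\ge c$, and therefore $r\ge c$. By comparison with spheres, each point of $\Gamma^{\eps,s}(t)$ is within $\sqrt{2mt}$ of $\Gamma^{\eps,s}(0)$. Lemma \ref{lemm:pseudo} gives $r\ge\sqrt t$ for $|z|\le c_1/\eps$ and small $t$.

(iii) By \cite[\S7]{Ilm94} and \cite{Whi05}, a subsequence converges to a unit-regular integral Brakke flow starting from $M_s\times\RR$. For a test function $\varphi$,
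\[
\int_{\Gamma(t)}\partial_z\varphi=\int_{\Gamma(t)}(\nu\cdot e_z)\,(\partial_\nu\varphi-\varphi\,\bH\cdot\nu).
\]
Locally, $\iint|\bH|^2$ is bounded and $\iint(\nu\cdot e_z)^2\le\eps_j\iint u\to0$. So the limit is invariant in the $z$-direction at almost every time. After replacing it by its left limit at countably many times, it is a product $\cM\times\RR$; cf.\ \cite[\S8]{Ilm94}. Comparison with a large sphere bounds the support of $\cM$.
\end{proof}

\section{Shrinkers with bounded first eigenvalue}\label{app:shrinkers}

\begin{lemma}\label{lemm:weight}
Let $V_0$ be an $n$-varifold in $\RR^{n+1}$ that is stationary for Gaussian area. Let $\Sigma_0$ be an open subset of its smooth part with $\beta(\Sigma_0)\le b$, where $b>0$. Then $V_0\times\RR$ is stationary, and $\Sigma_0\times\RR$ is stable, for the conformal metric whose $m$-area element is $e^{-|x|^2/4+\sqrt{2b}\,z}\,d\cH^m$.
\end{lemma}
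\begin{proof}
Stationarity holds because the extra factor depends only on the tangential coordinate $z$. The second variation is the weighted integral of $|\nabla\varphi|^2-(|A|^2+\frac12)\varphi^2$. It is nonnegative by \eqref{eq:beta} and the Hardy inequality $\int(\partial_z\varphi)^2e^{\sqrt{2b}z}\,dz\ge\frac b2\int\varphi^2e^{\sqrt{2b}z}\,dz$.
\end{proof}

\begin{lemma}\label{lemm:shrinkers}
Let $n\le6$ and $\Lambda,b<\infty$. A non-generic shrinker has mean curvature of both signs, $\beta>2$ and $d\le n-2$. The non-generic shrinkers with $\lambda\le\Lambda$ and $\beta\le b$ form a compact set for locally smooth convergence with multiplicity one. On this set $d$ and $-\beta$ are upper semicontinuous. In particular, $\fd(n,\Lambda)$ is attained if it is finite, and \eqref{eq:d} holds.
\end{lemma}
\begin{proof}
The first assertion follows from \cite[Theorems 9.36 and 10.1]{CM12} and the classification of embedded shrinking curves \cite{AL}.

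Let $\Sigma_i$ be a sequence in the set. Apply Lemma \ref{lemm:weight}, (W1) and (W2) to $\Sigma_i\times\RR$. The limit is invariant in the $z$-direction, so its discrete singular set is empty. Thus $\Sigma_i$ subconverges smoothly, with some multiplicity, to a shrinker $\Sigma$. It is nonempty and connected by the Frankel property. If the multiplicity were at least two, the normalized distance between adjacent sheets would converge to a positive solution of $(\Delta-\frac12x\cdot\nabla+|A|^2+\frac12)w=0$ on $\Sigma$. That would force $\beta(\Sigma)\le0$, whereas cutoffs of the constant function show $\beta(\Sigma)\ge1$. So the multiplicity is one.

The limit is not a hyperplane, by \cite{Whi05}. It is not a sphere or a cylinder, because these are isolated up to rotation among shrinkers of bounded entropy \cite{CIM}. Semicontinuity is clear from the definitions. Finally, shrinkers with $\beta>b$ have $d-\beta<n-2-b$, so a finite supremum $\fd(n,\Lambda)$ is attained on one of these compact sets.
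\end{proof}

\end{document}
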